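# Destroying P-points by ccc forcing, and a small filter contained in no P-filter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every model of ZFC has a ccc extension with no P-points, and in fact with no nowhere dense ultrafilters. This answers a question of Hart and van Mill. In the extension, $\mathfrak p=\mathfrak d=\operatorname{cof}(\mathcal M)$ is any prescribed uncountable regular cardinal. By the same method, and from large cardinals, it is consistent that some filter generated by fewer than $\mathfrak b$ sets is contained in no P-filter.

## 1. Introduction

Filters are proper filters on $\omega$ containing the cofinite sets. Kunen, Medini and Zdomskyy [KMZ] proved that a filter is countable dense homogeneous if and only if it is a non-meager P-filter. In particular, the countable dense homogeneous ultrafilters are exactly the P-points. This paper concerns the existence of these objects.

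An ultrafilter $\mathcal U$ is *nowhere dense* [Ba] if every $f:\omega\to2^\omega$ maps some member of $\mathcal U$ onto a nowhere dense set. Every P-point is nowhere dense, because $f$ converges along one of its members.

### Previous results

P-points exist if $\mathfrak d=\mathfrak c$ (Ketonen [Ke]). Nowhere dense ultrafilters exist if $\operatorname{cof}(\mathcal M)=\mathfrak c$ (Brendle [Br]).

Shelah constructed a model with no P-points (see [W]), and later one with no nowhere dense ultrafilters [Sh]. Both have $\mathfrak c=\aleph_2$. Chodounský and Guzmán [CG] obtained models with no P-points and arbitrarily large continuum; see also [CGV]. All these models are $\omega^\omega$-bounding extensions of models of CH, so they satisfy $\mathfrak d=\aleph_1$. I know of no earlier model without P-points in which $\mathfrak d>\aleph_1$.

P-points exist in many ccc extensions, by work going back to Kunen and Roitman (see [FB, DG]). Hart and van Mill [HvM] ask whether some ccc extension of $L$ has no P-points. They note that it is unknown whether ccc forcing can kill P-points.

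Non-meager P-filters exist if $\operatorname{cof}([\mathfrak d]^\omega)=\mathfrak d$, and the failure of this equality requires large cardinals ([JMPS], [BJ, §4.4.C]). The usual proof is a recursion of length $\mathfrak d$ that can start from any small filter base. It therefore gives:

> **(E)** Every filter generated by fewer than $\mathfrak d$ sets is contained in a non-meager P-filter.

Whether non-meager P-filters exist in ZFC is Question 1 of [KMZ], and it remains open [Me].

### New results

**Theorem A.** *Let $\kappa$ be an uncountable regular cardinal. There is a poset with precaliber $\aleph_1$, hence ccc, which forces:*

1. *$\mathfrak p=\operatorname{cof}(\mathcal M)=\kappa$ and $\mathfrak c=(2^\kappa)^V$;*
2. *there are no nowhere dense ultrafilters, and hence no P-points.*

Nothing is assumed about the ground model, so this answers the question of Hart and van Mill. By first adding Cohen reals, one can have $\mathfrak c=\lambda$ for any cardinal $\lambda=\lambda^\kappa>\kappa$. Thus no fixed lower bound on $\mathfrak p$, $\mathfrak b$, $\mathfrak d$ or $\operatorname{cov}(\mathcal M)$ implies that P-points exist. In these models no ultrafilter is countable dense homogeneous [KMZ], and every atomless $\sigma$-centered forcing adds a Cohen real [BS].

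**Theorem B.** *Suppose $\mu$ is measurable and $2^\mu=2^{\mu^+}$. In a cardinal-preserving extension, $\mathfrak b=\mathfrak d=\mu^+$ and some filter generated by $\mu$ sets is contained in no P-filter.*

The hypothesis is consistent relative to a supercompact cardinal, by Silver's theorem [J, Ch. 21]. So, granting large cardinals, (E) is independent of ZFC. Theorem B does **not** settle Question 1 of [KMZ]: I do not know whether its model contains a non-meager P-filter.

### Method

As in the proofs of Shelah and of Chodounský and Guzmán, we make two would-be members of a filter almost disjoint. We add generic objects indexed by the branches of $2^{<\kappa}$. Two branches that split at level $\varepsilon$ are *tied* by a requirement of level $\varepsilon$.

At each level, Hechler-style promises capture every name that does not mention two branches which still agree there. Below that level, such branches can therefore be identified. We extend a condition by making this identification, extending the resulting condition, and pulling the extension back.

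Conditions will be finite sets, and $q$ *extends* $p$ if $q\supseteq p$.

## 2. The tree

Let $\kappa$ be uncountable and regular, and let $T=2^\kappa$. For distinct *branches* $\alpha,\beta\in T$, let $\Delta(\alpha,\beta)$ be the first place where they differ. Write $\alpha\equiv_\varepsilon\beta$ if $\alpha{\restriction}\varepsilon=\beta{\restriction}\varepsilon$.

A subset of $T$ is *$\varepsilon$-separated* if no two distinct members are $\equiv_\varepsilon$-equivalent. A set of size less than $\kappa$ is $\varepsilon$-separated for all large $\varepsilon<\kappa$.

**Lemma 1.** For every $r:T\to\kappa$ there are $\alpha\ne\beta$ with $\Delta(\alpha,\beta)\ge\max(r(\alpha),r(\beta))$.

*Proof.* Otherwise each $T_\varepsilon=\{\alpha:r(\alpha)\le\varepsilon\}$ is $\varepsilon$-separated. Define $\gamma\in T$ recursively. At most one $\alpha\in T_\varepsilon$ extends $\gamma{\restriction}\varepsilon$. If there is one, put $\gamma(\varepsilon)=1-\alpha(\varepsilon)$, and otherwise put $\gamma(\varepsilon)=0$. Then $\gamma$ lies in no $T_\varepsilon$, a contradiction. ∎

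## 3. Proof of Theorem A

### 3.1. Patterns, terms and substitutions

Let $X$ be the countable set of sequences in $(2\times\omega)^\omega$ that are eventually $(0,0)$. Let $0\in X$ be the constant sequence. For $x\in X$, let $\bar x\in2^\omega$ be its sequence of first components.

Let $\Gamma_n$ be the group of permutations of $X$ that apply a permutation of $(2\times\omega)^n$ to the first $n$ places and leave the other places unchanged. The group $\Gamma=\bigcup_n\Gamma_n$ acts transitively on $X$.

A *pattern* is a nonempty finite partial function $\sigma$ from $\omega$ to $2$. Put $U_\sigma=\{x\in X:\sigma\subseteq\bar x\}$. We say $\sigma$ is *above $n$* if $\min\operatorname{dom}\sigma\ge n$. In that case $U_\sigma$ is $\Gamma_n$-invariant.

**Lemma 2.** Given a pattern $\sigma$ and a finite set $B$, there are $\pi_\alpha\in\Gamma$ for $\alpha\in B$ such that, for every $x\in X$, at most one $\alpha$ has $\pi_\alpha(x)\notin U_\sigma$.

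*Proof.* Take $n$ with $\operatorname{dom}\sigma\subseteq n$. The elements of $(2\times\omega)^n$ whose first components do not extend $\sigma$ form an infinite, coinfinite set. Choose permutations under which this set has pairwise disjoint preimages. ∎

Let $\mathbb G=\bigcup_n(\Gamma_n)^{\omega\cup\{*\}}$. For $g\in\mathbb G$, let $|g|$ be the least $n$ such that all components of $g$ lie in $\Gamma_n$. The group $\mathbb G$ acts on $X^\omega$ by $(gy)(m)=g_m(y(m))$. The component $g_*$ plays no part in the action and serves only as a marker. Put
$$\Omega_l=\{y\in X^\omega:y(m)=0\text{ for all }m<l\}.$$

A *term* is a formal product $g\cdot\alpha$ with $g\in\mathbb G$ and $\alpha\in T$. We identify $\alpha$ with $1\cdot\alpha$. An *assignment* is a map $z:T\to X^\omega$, extended to terms by $z(g\cdot\alpha)=gz(\alpha)$.

An *$\varepsilon$-substitution* $f$ assigns to each $\alpha$ a term $f(\alpha)=f_\alpha\cdot\alpha'$ with $\alpha'\equiv_\varepsilon\alpha$. It acts on terms by $f(g\cdot\alpha)=gf_\alpha\cdot\alpha'$. It is *invertible* if $\alpha\mapsto\alpha'$ is a bijection.

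On an $\varepsilon$-separated set, every $\varepsilon$-substitution agrees with an invertible one: use at most one transposition in each $\equiv_\varepsilon$-class.

### 3.2. The forcing

Conditions are finite sets of *atoms*. Each atom has a *level* in $\{-1\}\cup\kappa$ and a *support*, which is a subset of $T$ of size less than $\kappa$. The support of a collection of atoms is the union of their supports. We write $\mathbb P_\varepsilon$ for the set of conditions all of whose atoms have level below $\varepsilon$. The definitions below are made by recursion on the level.

An *$\varepsilon$-cover* is a family $\mathcal D$ of finite sets of atoms of level below $\varepsilon$ such that:

- the total support of $\mathcal D$ is $\varepsilon$-separated;
- every $p\in\mathbb P_\varepsilon$ has an extension in $\mathbb P_\varepsilon$ that includes a member of $\mathcal D$.

An *$\varepsilon$-code* $F$ consists of $\varepsilon$ and a sequence $(F_n)_{n<\omega}$ with $\varepsilon$-separated total support. Each $F_n$ is a countable set of pairs $(d,\tau)$, where $\tau$ is a pattern above $n$, and the sets $d$ appearing in $F_n$ form an $\varepsilon$-cover. Codes will come from names for nowhere dense sets.

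An *$\varepsilon$-family* $o$ consists of $\varepsilon$ and the following data.

- A sequence of fewer than $\kappa$ terms. Their branches form an $\varepsilon$-separated set, the support of $o$.
- Countable families $A_{i,n}$, for $i<\nu$ and $n<\omega$, where $\nu<\kappa$. Their members are finite sets of atoms of level below $\varepsilon$, supported inside the support of $o$.

We require that for every finite $w\subseteq\nu$ and $j<\omega$, the sets $\bigcup_{i\in w}d_i$, with $n\ge j$ and $d_i\in A_{i,n}$ for all $i\in w$, form an $\varepsilon$-cover. Families will come from names for filter bases.

There are five kinds of atoms. Here $j,k,m,n,u<\omega$.

| Atom | Level | Support |
|---|---|---|
| *value* $[\alpha,m,x]$, with $x\in X$ | $-1$ | $\{\alpha\}$ |
| *entry* $[\varepsilon,k,\sigma]$, with $\sigma$ a pattern above $k$ | $\varepsilon$ | $\varnothing$ |
| *tie* $[s,t,j,u]$, with $s,t$ terms on branches $\alpha\neq\beta$ | $\Delta(\alpha,\beta)$ | $\{\alpha,\beta\}$ |
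| *promise* $[F,j]$, with $F$ an $\varepsilon$-code | $\varepsilon$ | that of $F$ |
| *family atom* $[o,n]$ or $[o,i,j]$, with $o$ an $\varepsilon$-family and $i<\nu$ | $\varepsilon$ | that of $o$ |

An assignment $z$ *satisfies* the value $[\alpha,m,x]$ if $z(\alpha)(m)=x$. It satisfies a tie $[s,t,j,u]$ of level $\varepsilon$ *in $p$* if for every $m\ge u$ there is an entry $[\varepsilon,k,\sigma]\in p$ with $k\ge j$ and
$$z(s)(m)\in U_\sigma\quad\text{or}\quad z(t)(m)\in U_\sigma .$$

A finite set $p$ of atoms is a **condition** if the following hold.

- **(C1)** For each $(\varepsilon,k)$ there is at most one entry $[\varepsilon,k,\sigma]\in p$.
- **(C2)** If $[F,j]\in p$ has level $\varepsilon$, and $[\varepsilon,k,\sigma]\in p$ with $k\ge j$, then some $(d,\tau)\in\bigcup_nF_n$ has $d\subseteq p$ and $\tau\subseteq\sigma$.
- **(C3)** If $[o,i,j],[o,n]\in p$ and $n\ge j$, then $d\subseteq p$ for some $d$ in the set $A_{i,n}$ of $o$.
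- **(C4)** $p$ has a *schedule*. This is a pair $(l,h)\in\omega\times\mathbb G^T$ such that, for every $y\in\Omega_l$, the assignment $\alpha\mapsto h_\alpha y$ satisfies all values and ties of $p$ in $p$.

We call the sets $d$ in (C2) and (C3) *witnesses*. Let $\mathbb P=\mathbb P_\kappa$. If $p$ is a condition, so is $p{\restriction}\varepsilon$, the set of its atoms of level below $\varepsilon$. A schedule remains a schedule when $l$ is increased, and every value in $p$ has $m<l$.

Substitutions act on atoms. If $f(\alpha)=g\cdot\alpha'$, then $f[\alpha,m,x]=[\alpha',m,g_m^{-1}(x)]$. Entries are fixed. In the other atoms, $f$ is applied to all the terms and atoms from which they are built. Thus $f(a)$ depends only on the restriction of $f$ to the support of $a$. For a value or tie $a$, and a fixed set of entries,
$$z\text{ satisfies }f(a)\iff z\circ f\text{ satisfies }a.\tag{1}$$

**Lemma 3.** An $\varepsilon$-substitution maps atoms of level below $\varepsilon$ to atoms of the same level. An invertible one induces an automorphism of $\mathbb P_\varepsilon$. Every $\varepsilon$-substitution maps $\varepsilon$-covers, $\varepsilon$-codes and $\varepsilon$-families to objects of the same kind.

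*Proof.* We use induction on $\varepsilon$. The first assertion follows from the third at smaller levels, together with the fact that $\Delta(\alpha',\beta')=\Delta(\alpha,\beta)$ whenever the latter is below $\varepsilon$.

For the second, (C1)–(C3) are plainly preserved. By (1), a schedule $(l,h)$ is transported by setting $h'_{\alpha'}=f_\alpha^{-1}h_\alpha$.

The third follows from the second, because on an $\varepsilon$-separated support the substitution agrees with an invertible one. ∎

### 3.3. Folding

The posets $\mathbb P_\varepsilon$ need not be complete suborders of $\mathbb P$. The next lemma is the substitute.

**Lemma 4.** If $p\in\mathbb P$ and $\mathcal D$ is an $\varepsilon$-cover, then $p$ has an extension that includes a member of $\mathcal D$ and adds only atoms of level below $\varepsilon$.

*Proof.* Fix a schedule $(l,h)$ for $p$. Choose a representative $\hat\alpha$ of each $\equiv_\varepsilon$-class, and define the *fold* $f(\alpha)=h_\alpha\cdot\hat\alpha$.

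We first arrange that $f$ is injective on the finitely many families $o$ for which $p{\restriction}\varepsilon$ contains a family atom. Distinct families with the same level and the same sequence of terms have distinct images, since $f$ agrees with an invertible substitution on their common support. So suppose two sequences of terms differ at some position, with terms $g\cdot\alpha\ne g'\cdot\beta$ there. If $\alpha=\beta$, their images differ. If $\alpha\ne\beta$, it suffices that $(gh_\alpha)_*\ne(g'h_\beta)_*$. The markers $(h_\alpha)_*$ are irrelevant to the schedule and $\Gamma$ is infinite, so we can choose them to satisfy these finitely many inequalities.

Put
$$q_0=f(p{\restriction}\varepsilon)\cup\{[\hat\alpha,m,0]:m<l,\ \alpha\text{ is a branch of a tie in }p\}.$$
Then $q_0\in\mathbb P_\varepsilon$. Indeed, (C1) and (C2) are inherited, and (C3) follows from the injectivity just arranged. By (1), the pair $(l,1)$ is a schedule. By Lemma 3 there are $d\in\mathcal D$ and $q\in\mathbb P_\varepsilon$ with $q\supseteq q_0\cup f(d)$.

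We now build a finite set $r$ of atoms of level below $\varepsilon$ with $f(r)\subseteq q$. Start with $(p{\restriction}\varepsilon)\cup d$ and all entries of $q$. Go downwards through the finitely many levels of atoms of $q$. Each instance of (C2) or (C3) in $r$ at the current level is mapped by $f$ to an instance in $q$. That instance has a witness of the form $f(d')\subseteq q$, where $d'$ is suitable for the original instance. Add $d'$ to $r$. This adds only finitely many atoms, all of lower level, so the process ends.

The set $p\cup r$ satisfies (C1)–(C3). Let $(l',h')$ be a schedule for $q$, and put $h''_\alpha=h_\alpha h'_{\hat\alpha}$. We check that $(l',h'')$ is a schedule for $p\cup r$.

Let $y\in\Omega_{l'}$. By (1), the assignment $\alpha\mapsto h''_\alpha y$ satisfies the values and ties in $r$. Any other tie of $p$ has level at least $\varepsilon$, so its branches satisfy $\hat\alpha=\hat\beta$. The values put into $q_0$ ensure that $y^*=h'_{\hat\alpha}y$ belongs to $\Omega_l$. The two branches are assigned $h_\alpha y^*$ and $h_\beta y^*$. So the tie is satisfied, because $(l,h)$ is a schedule for $p$. ∎

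### 3.4. Density and the chain condition

A pattern $\sigma$ *serves* a tie $[g\cdot\alpha,g'\cdot\beta,j,u]$ of level $\varepsilon$ in $p$ if $p$ has an entry $[\varepsilon,k,\tau]$ with $k\ge j$, $\tau\subseteq\sigma$, and $\tau$ above $\max(|g|,|g'|)$. This does not depend on $u$.

**Lemma 5.** Let $p\in\mathbb P$.

(a) Suppose $p$ has no entry at $(\varepsilon,k)$, and let $n<\omega$. Then $p$ has an extension containing an entry $[\varepsilon,k,\sigma]$ with $\sigma$ above $n$, whose other new atoms have level below $\varepsilon$.

(b) For every finite set $R$ of ties there are $q\supseteq p$ and a pattern $\sigma$ serving every tie of $q\cup R$ in $q$.

(c) Given such $q$ and $\sigma$, let $(l,h)$ be a schedule for $q$. Let $B$ be a finite set containing the branches of the ties of $q\cup R$, and take $\pi_\alpha$ from Lemma 2. Replace $h_{\alpha,m}$ by $\pi_\alpha$ for $\alpha\in B$ and $m\ge l$. The result is a schedule for $q\cup\{[s,t,j,l]:[s,t,j,u]\in R\}$.

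*Proof.* (a) For each promise $[F,j]\in p$ of level $\varepsilon$ in turn, use Lemma 4 to include some $d$ with $(d,\tau)\in F_{n'}$. Each time, take $n'$ larger than $n$, than $k$, and than all elements of the domains of the patterns already chosen. Let $\sigma$ be the union of these patterns. If there are no such promises, take any pattern above $\max(n,k)$.

(b) We prove the following by induction on $\varepsilon\le\kappa$. For all $p$ and $n$ there are $q\supseteq p$, adding only atoms of level below $\varepsilon$, and a pattern above $n$ serving all ties of $q\cup R$ of level below $\varepsilon$.

This is trivial if $p\cup R$ has no tie below level $\varepsilon$. Otherwise let $\eta$ be the largest level of such a tie. By (a), add an entry $[\eta,k,\tau]$ with $\tau$ above $n$, where $k$ and $\min\operatorname{dom}\tau$ are so large that $\tau$ serves the ties of level $\eta$. Then apply the induction hypothesis to $\eta$ and a number larger than $\max\operatorname{dom}\tau$. Take the union of the two patterns.

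(c) Nothing changes at times $m<l$. At a time $m\ge l$, one of the two branches of any given tie receives a value in $U_\sigma\subseteq U_\tau$, where $\tau$ is as in the definition of serving. Both $g_m$ and $g'_m$ preserve $U_\tau$. ∎

**Lemma 6.** $\mathbb P$ has precaliber $\aleph_1$.

*Proof.* Let $p_i$, $i<\omega_1$, be conditions. After extending them, we may assume that a pattern $\sigma_i$ serves all ties of $p_i$. Fix schedules $(l_i,h^i)$. Let $B_i$ be the set of branches of values and ties in $p_i$. Add to $p_i$ the values $[\alpha,m,h^i_{\alpha,m}(0)]$ for $\alpha\in B_i$ and $m<l_i$.

The *core* of $p_i$ is the finite function that records:

- for each $\alpha\in B_i$, its sequence of values;
- for each level $\varepsilon\ge0$ of an atom of $p_i$, the set $\{(k,\sigma):[\varepsilon,k,\sigma]\in p_i\}$;
- for each $o$ having a family atom in $p_i$, the set $\{n:[o,n]\in p_i\}$.

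Cores take values in a fixed countable set. By the $\Delta$-system lemma, uncountably many $p_i$ have the same $l$, the same $\sigma$, and pairwise compatible cores.

The union of finitely many of these satisfies (C1)–(C3), because each instance of those requirements already arises in one $p_i$. To get a schedule, let $B$ be the union of their sets $B_i$. For $\alpha\in B$ and $m<l$, choose $h_{\alpha,m}$ sending $0$ to the recorded value. For $m\ge l$, use the permutations $\pi_\alpha$ of Lemma 2. Ties hold before time $l$ because of the recorded values. They hold from time $l$ on by the argument for Lemma 5(c). ∎

### 3.5. The extension

Let $G$ be $\mathbb P$-generic. By increasing $l$ in a schedule, we can add a value at any $(\alpha,m)$. So the values in $G$ define functions $x_\alpha\in X^\omega$.

By Lemma 5(a), $G$ contains exactly one entry $[\varepsilon,k,\sigma_{\varepsilon,k}]$ for each $\varepsilon$ and $k$. Since $\sigma_{\varepsilon,k}$ is above $k$, the sets
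$$N_{\varepsilon,j}=\{r\in2^\omega:\sigma_{\varepsilon,k}\not\subseteq r\text{ for all }k\ge j\}$$
are closed and nowhere dense. They increase with $j$.

By Lemma 5(b) and (c), for all $\alpha\ne\beta$ and all $j$, some tie $[\alpha,\beta,j,u]$ lies in $G$. For $m\ge u$, apply (C4) to a condition in $G$ that contains this tie and the two values at time $m$. With $\varepsilon=\Delta(\alpha,\beta)$, we obtain
$$\{m:\overline{x_\alpha(m)}\in N_{\varepsilon,j}\text{ and }\overline{x_\beta(m)}\in N_{\varepsilon,j}\}\text{ is finite.}\tag{2}$$

**Lemma 7.** Let $\dot N$ name a nowhere dense subset of $2^\omega$. For all large $\varepsilon<\kappa$, it is forced that $\dot N\subseteq N_{\varepsilon,j}$ for some $j$.

*Proof.* For each $n$ there is a pattern $\tau$ above $n$ that no member of $N$ extends. It is found by treating the $2^n$ initial segments of length $n$ in turn. Choose a maximal antichain of conditions $d$ deciding such a $\tau$, and let $F_n$ be the countable set of resulting pairs $(d,\tau)$.

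For all large $\varepsilon$, these antichains lie in $\mathbb P_\varepsilon$ and their total support is $\varepsilon$-separated. They are then $\varepsilon$-covers, since a common extension in $\mathbb P$ can be restricted to $\mathbb P_\varepsilon$. So they define an $\varepsilon$-code $F$.

Any condition can be extended by $[F,j]$, with $j$ larger than the position $k$ of each of its entries. By (C2), this forces $\dot N\subseteq N_{\varepsilon,j}$. ∎

**There are no nowhere dense ultrafilters.** Suppose $\mathcal U\in V[G]$ is one. For each $\alpha$, choose a nowhere dense set $N_\alpha$ with
$$Z_\alpha=\{m:\overline{x_\alpha(m)}\in N_\alpha\}\in\mathcal U .$$
In $V$, fix a sequence of names for the $N_\alpha$, each forced to be nowhere dense. Let $r(\alpha)$ be the threshold given by Lemma 7. Lemma 1 gives $\alpha\neq\beta$ with $\varepsilon=\Delta(\alpha,\beta)\ge\max(r(\alpha),r(\beta))$. Then $N_\alpha\cup N_\beta\subseteq N_{\varepsilon,j}$ for some $j$. By (2), $Z_\alpha\cap Z_\beta$ is finite, a contradiction.

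**$\operatorname{cof}(\mathcal M)\le\kappa$.** By Lemma 7, every meager set is contained in one of the $\kappa$ meager sets $\bigcup_jN_{\varepsilon,j}$.

**$\mathfrak p\ge\kappa$.** Let $\dot C_i$, for $i<\nu<\kappa$, be names for subsets of $\omega$ whose finite intersections are forced to be infinite. For each $i$ and $n$, choose a maximal antichain deciding $n\in\dot C_i$. Let $A_{i,n}$ consist of its members that force this statement. Take a sequence of terms listing the total support. For large $\varepsilon$ these data form an $\varepsilon$-family $o$, by the restriction argument in Lemma 7.

Let $C=\{n:[o,n]\in\bigcup G\}$. Given $p$, let $w$ be the set of $i$ for which some $[o,i,j]$ lies in $p$. Lemma 4 lets us include witnesses from $A_{i,n}$ for all $i\in w$, with a common and arbitrarily large $n$. We can then add $[o,n]$. So $C$ is infinite. We can also always add $[o,i,j]$ with $j$ large, so $C\subseteq^*C_i$ for each $i$.

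Since $\mathfrak p\le\operatorname{cof}(\mathcal M)$, both cardinals equal $\kappa$.

**The continuum.** By induction on levels, $|\mathbb P|\le2^\kappa$ in $V$. Hence $\mathfrak c\le(2^\kappa)^V$.

For the reverse inequality, we show that $x_\alpha\neq x_\beta$ when $\alpha\ne\beta$. Extend a given condition and take a schedule as in Lemma 5(c), with $\alpha,\beta\in B$. For the permutations constructed in Lemma 2 there is an $x$ with $\pi_\alpha(x)\notin U_\sigma$, and so $\pi_\alpha(x)\ne\pi_\beta(x)$. Choose $\pi\in\Gamma$ with $\pi(0)=x$. Replace every $h_{\gamma,l}$ by $h_{\gamma,l}\pi$, and replace $l$ by $l+1$. This is still a schedule, and it allows us to add different values for $\alpha$ and $\beta$ at time $l$.

This proves Theorem A. ∎

## 4. Proof of Theorem B

Now there will be only $\mu<\kappa$ basic reals, and each branch will be represented by an $\omega$-sequence of them. Different sequences overlap, which makes the chain condition harder to prove.

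### 4.1. The ground model

In $V_0$, let $\mu$ be measurable, let $\kappa=\mu^+$, and assume $2^\mu=2^\kappa$. Put $T=(2^\kappa)^{V_0}$, and fix in $V_0$ distinct sets $E_\alpha\subseteq\mu$ for $\alpha\in T$.

Let $V$ be obtained by adding a Prikry sequence $(\mu_k)_{k<\omega}$ for a normal measure on $\mu$. This forcing is $\kappa$-cc and preserves cardinals [J, Ch. 21]. Put
$$\Lambda=\{(\nu,a):\nu<\mu,\ a\subseteq\nu\}^{V_0},\qquad b_\alpha(k)=(\mu_k,E_\alpha\cap\mu_k).$$
Then $|\Lambda|=\mu$, and $b_\alpha(k)\ne b_\beta(k')$ whenever $k\neq k'$. We call the members of $\Lambda$ *coordinates*.

Call $Y\subseteq T$ *tame* if $Y\in V_0$ and $|Y|\le\aleph_1$. Call $k$ *safe for $(S,Y,\varepsilon)$* if no two distinct $\alpha\equiv_\varepsilon\beta$ in $Y$ have both $b_\alpha(k)\in S$ and $b_\beta(k)\in S$.

A countable $S\subseteq\Lambda$ is *$\varepsilon$-small* if, for every tame $Y$, all large $k$ are safe for $(S,Y,\varepsilon)$. Smallness is preserved by taking subsets, by making finite changes, and by increasing $\varepsilon$.

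**Lemma 8.** The following hold in $V$.

(a) The conclusion of Lemma 1 holds for $T$.

(b) Every subset of $T$ of size at most $\aleph_1$ is covered by an increasing $\omega$-sequence of tame sets.

(c) For tame $Y$, the map $\alpha\mapsto b_\alpha(k)$ is injective on $Y$ for all large $k$.

(d) Every countable $S\subseteq\Lambda$ is $\varepsilon$-small for some $\varepsilon<\kappa$.

*Proof.* By the $\kappa$-cc, every function $T\to\kappa$ is bounded pointwise by one in $V_0$. This gives (a). Part (c) holds because $\mu$ is regular in $V_0$.

Consider a name for a sequence $(e_i)_{i<\theta}$ of elements of $V_0$, where $\theta\in\{\omega,\omega_1\}$. For a stem $v$, let $S(v)$ be the set of objects that some condition with stem $v$ forces to be some particular $e_i$. Conditions with the same stem are compatible, so $|S(v)|\le|\theta|$. Each $e_i$ belongs to $S(\mu_0,\dots,\mu_{m-1})$ for all large $m$. Taking $\theta=\omega_1$ gives (b).

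For (d), take $\theta=\omega$ and let the sequence enumerate $S$. Work in $V_0$. For a branch $\alpha$, a stem $t$, and $|t|\le k<m$, consider the following statement about end-extensions $v$ of $t$ of length $m$:
$$(v(k),E_\alpha\cap v(k))\in S(v).$$
By Rowbottom's theorem there is a measure-one set $H_{\alpha,t}$ such that, when the new points of $v$ lie in $H_{\alpha,t}$, the truth value depends only on $(k,m)$. Let $C$ be the set of $\alpha$ for which this value is "true" for some $(t,k,m)$.

For fixed $(t,k,m)$, only countably many $\alpha$ qualify. Otherwise, intersect $\aleph_1$ of the sets $H_{\alpha,t}$, and choose $v$ from the intersection with $v(k)$ so large that the sets $E_\alpha\cap v(k)$ are distinct. Then $S(v)$ would be uncountable. Hence $|C|\le\mu$, and $C$ is $\varepsilon$-separated for some $\varepsilon<\kappa$.

Let $Y$ be tame. By density, the generic filter contains a condition $(t,H)$ with $H\subseteq\bigcap_{\alpha\in Y}H_{\alpha,t}$. Then $b_\alpha(k)\notin S$ for all $\alpha\in Y\setminus C$ and $k\ge|t|$. So $S$ is $\varepsilon$-small. ∎

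### 4.2. The forcing

Work in $V$. We reuse the notation of Section 3, now with $X=\omega$ and $\mathbb G=\operatorname{Sym}(\omega)^\omega$. Terms are $g\cdot\xi$ with $\xi\in\Lambda$, and supports are countable subsets of $\Lambda$. A substitution $f(\xi)=f_\xi\cdot\xi'$ must satisfy $f(\xi)=\xi$ for all but finitely many $\xi$.

We define $\mathbb Q_\varepsilon$ and $\mathbb Q=\mathbb Q_\kappa$ by recursion, from the following atoms.

- *Values* $[\xi,m,x]$, as before.
- *Entries* $[\varepsilon,k,n]$, with $k,n<\omega$. These have level $\varepsilon$ and empty support.
- *Ties* $[\alpha,\beta,(s_k)_k,(t_k)_k,u]$. Here $\alpha\ne\beta$ are the *branches* of the tie, and $s_k,t_k$ are terms equal to $b_\alpha(k),b_\beta(k)$ for all large $k$. The level is $\Delta(\alpha,\beta)$. The support is the set of coordinates of all the terms.
- *Promises* $[F,j]$ of level $\varepsilon$. Here $F$ consists of $\varepsilon$ and a sequence $(F_k)_k$ with $\varepsilon$-small total support. Each $F_k$ is a countable set of pairs $(d,n)$, where $n<\omega$ and $d$ is a finite set of atoms of level below $\varepsilon$. For each $k$, every condition in $\mathbb Q_\varepsilon$ must have an extension in $\mathbb Q_\varepsilon$ including one of the sets $d$ appearing in $F_k$.

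An atom *occurs in* a promise if it belongs to one of these sets $d$, or occurs in a promise belonging to one of them. Only countably many atoms occur in a promise. They have lower levels, and their supports are contained in its support.

A *schedule* for a finite set $p$ of atoms consists of $l<\omega$, $h\in\mathbb G^\Lambda$, and an *index* $k(\tau)<\omega$ for each tie $\tau\in p$. The *edge* of $\tau$ joins the coordinates of $s_{k(\tau)}$ and $t_{k(\tau)}$, and has the same level as $\tau$. We require:

- **(S1)** For every $y\in\Omega_l$, the assignment $z(\xi)=h_\xi y$ satisfies the values in $p$. Moreover, for each tie $\tau\in p$ of level $\varepsilon$ and each $m\ge u$, there is an entry $[\varepsilon,k,n]\in p$ with $n\le m$ such that $z(s_k)(m)$ or $z(t_k)(m)$ is even. When $m\ge l$, this holds with $k=k(\tau)$.
- **(S2)** If a promise in $p$ has level $\eta$, then no two distinct points of its support are joined by a path of edges of level at least $\eta$.

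A *condition* is a finite set $p$ of atoms that has a schedule and satisfies (C1) and the following form of (C2). If $[F,j]\in p$ has level $\varepsilon$ and $[\varepsilon,k,n]\in p$ with $k\ge j$, then some $(d,n')\in F_k$ has $d\subseteq p$ and $n'\le n$. Restrictions $p{\restriction}\varepsilon$ of conditions are again conditions.

Substitutions act as before, leaving the branches of ties unchanged. We say that $f$ *applies* to a promise if $\xi\mapsto\xi'$ is injective on its support. It applies to all other atoms.

By induction on $\varepsilon$, invertible substitutions induce automorphisms of $\mathbb Q_\varepsilon$ and map promises of level $\varepsilon$ to promises of level $\varepsilon$. This uses the invariance of smallness under finite changes. If $f$ applies to a promise, then it agrees on the support with an invertible substitution, so the image is again a promise.

From now on, conditions carry a chosen schedule. We use the following terminology.

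- A tie is *standard* if $s_k=b_\alpha(k)$ and $t_k=b_\beta(k)$ at its index $k$.
- A coordinate is *active* in $p$ if it has a value in $p$, or if it is the coordinate of $s_k$ or $t_k$ in a tie of $p$ whose level has an entry at $k$.
- $p$ is *saturated* if it contains $[\xi,m,h_{\xi,m}(0)]$ for all active $\xi$ and all $m<l$. We can always add these finitely many values.
- $q\supseteq p$ is an *$\varepsilon$-extension* if $l$ does not decrease, the atoms and indices at levels $\geq\varepsilon$ are unchanged, and $h_\xi h_\zeta^{-1}$ is unchanged whenever $\xi,\zeta$ are the ends of an edge of level $\geq\varepsilon$.
- An $\varepsilon$-extension is *conservative* if each new promise or tie occurs in a promise of $p{\restriction}\varepsilon$.

Both extension relations are transitive.

### 4.3. Folding and advancing

Let $p$ be saturated. Consider the graph on $\Lambda$ formed by its edges of level at least $\varepsilon$, and choose a representative $\hat\xi$ of each component. The substitution
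$$f(\xi)=h_\xi h_{\hat\xi}^{-1}\cdot\hat\xi$$
is called a *fold of $p$ at $\varepsilon$*. By (S2), it applies to all promises in $p$ of level at most $\varepsilon$.

**Lemma 9.** Let $f$ be a fold of $p$ at $\varepsilon$.

(a) The set $p\cup f(p{\restriction}\varepsilon)$ is an $\varepsilon$-extension of $p$, and $f(p{\restriction}\varepsilon)\in\mathbb Q_\varepsilon$.

(b) Let $d$ be a finite set of atoms of level below $\varepsilon$ to which $f$ applies. Let $q\supseteq f((p{\restriction}\varepsilon)\cup d)$ be a condition with schedule $(l^q,h^q,k^q)$, where $l^q\ge l$. Then $p$ has an $\varepsilon$-extension $p'\supseteq d$ such that:

- $f$ applies to $p'{\restriction}\varepsilon$ and maps it into $q$;
- $p'$ and $q$ have the same entries below level $\varepsilon$;
- every promise or tie of $p'$ outside $p\cup d$ occurs in a promise of $(p{\restriction}\varepsilon)\cup d$;
- the schedule of $p'$ has $l'=l^q$ and $h'_\xi=h_\xi h_{\hat\xi}^{-1}h^q_{\hat\xi}$, and $k'(\tau)=k^q(f(\tau))$ for ties below level $\varepsilon$.

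*Proof.* (a) Witnesses are mapped to witnesses. Keep $l$ and $h$, and give each new tie the index of one of its preimages. The assignments $z(\xi)=h_\xi y$ satisfy $z\circ f=z$, so (S1) holds.

Each $\xi$ is already joined to $\hat\xi$ by edges of level at least $\varepsilon$. So, for every $\eta$, the new edges do not change the components of the graph of edges of level at least $\eta$. If two distinct points in the support of an image promise were joined, their preimages would be joined in $p$. Thus (S2) holds. The same schedule works for the subset $f(p{\restriction}\varepsilon)$.

(b) Add $d$ and the entries of $q{\restriction}\varepsilon$ to $p$. Close under pulled-back witnesses, going downwards through the levels as in Lemma 4. The substitution $f$ applies to every added witness, because its support lies inside that of a promise to which $f$ applies. This gives (C1), (C2) and the first three items.

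By (1), the stated schedule satisfies (S1) below level $\varepsilon$. A higher tie holds before time $l$ because $p$ is saturated. From time $l$ on, it holds because the ends of its edge have the same representative $\hat\xi$. Indeed, each end $\xi$ is assigned $h_\xi y^*$ for the same $y^*=h_{\hat\xi}^{-1}h^q_{\hat\xi}y\in\Omega_l$.

For promises of level at least $\varepsilon$, (S2) is unchanged. A path violating (S2) for a lower promise $a$ would be mapped by $f$ to a path in $q$ violating (S2) for $f(a)$. Its ends remain distinct because $f$ applies to $a$. ∎

**Lemma 10.** Let $p\in\mathbb Q$.

(a) For all $\varepsilon<\kappa$ and $k<\omega$, some conservative $(\varepsilon+1)$-extension of $p$ has an entry at $(\varepsilon,k)$.

(b) Let $\varepsilon\le\kappa$ and $N:T\times T\to\omega$. Then $p$ has a conservative $\varepsilon$-extension in which every tie of level below $\varepsilon$ has these properties. It is standard, its index is at least $N(\alpha,\beta)$ for its branches $\alpha,\beta$, and no other tie shares its index or an end of its edge.

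(c) For $\alpha\ne\beta$, some extension of $p$ contains a tie $[\alpha,\beta,(b_\alpha(k))_k,(b_\beta(k))_k,u]$.

*Proof.* (a) Assume the entry is missing. Treat each promise $[F,j]\in p$ of level $\varepsilon$ in turn. Saturate the current condition $p$ and take a fold $f$ at $\varepsilon$. The image of the promise is a promise, so $f(p{\restriction}\varepsilon)$ has an extension in $\mathbb Q_\varepsilon$ including $f(d)$ for some $(d,n')\in F_k$. Pull this back by Lemma 9(b). Finally add $[\varepsilon,k,n]$, with $n$ at least all the numbers $n'$.

(b) We use induction on $\varepsilon$. If $p$ has no tie below level $\varepsilon$, there is nothing to do. Otherwise let $\eta$ be the largest level of such a tie. Choose distinct large numbers $k_\tau$ for the ties $\tau$ of level $\eta$. For a tie with branches $\alpha,\beta$, we require:

- $k_\tau$ exceeds $N(\alpha,\beta)$ and all present indices, and $\tau$ would be standard with this index;
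- $b_\alpha(k_\tau)$ and $b_\beta(k_\tau)$ are distinct and lie on no present edge;
- no promise in $p$ of level at most $\eta$ has both points in its support.

The last requirement can be met because these supports are $\eta$-small and $\{\alpha,\beta\}$ is tame.

Use (a) to obtain entries at each $(\eta,k_\tau)$. Then use the induction hypothesis at $\eta$, with lower bounds exceeding $N$ and all the $k_\tau$. These extensions are conservative, so the last requirement remains true.

Increase $l$ beyond the numbers $n$ in the entries $[\eta,k_\tau,n]$. For $m\ge l$, redefine $h_{\xi,m}$ at the two points chosen for each $\tau$. Use the identity at one, and a permutation exchanging the even and the odd numbers at the other. Finally give $\tau$ the index $k_\tau$.

Each new edge is disjoint from all the other edges. So (S1) holds, and (S2) follows from the last requirement.

(c) Carry out the step in (b) with $\eta=\Delta(\alpha,\beta)$, treating the new tie along with the existing ties of that level. Insert it at the end, with $u=l$. ∎

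### 4.4. The chain condition

Let $p_i$, $i<\omega_1$, be conditions. We shall find two that are compatible.

By Lemma 8(b), choose tame sets $Y_0\subseteq Y_1\subseteq\cdots$ covering the branches of all ties that belong to some $p_i$ or occur in one of its promises. We consider only conditions with this same covering property. Conservative extensions and substitutions preserve it. For a tie $\tau$, let $Y(\tau)$ be the first $Y_n$ containing both its branches.

Let $M$ be a countable elementary submodel of a large $H(\chi)$ containing all these objects. For $\eta<\kappa$, put
$$\eta^*=\sup\{\zeta+1:\zeta\in M,\ \zeta\le\eta\}.$$
By elementarity,
$$\text{if }\gamma\mapsto b_\gamma(k)\text{ is injective on }Y_n,\ \alpha\in Y_n\text{ and }b_\alpha(k)\in M,\text{ then }\alpha\in M.\tag{3}$$

The next lemma produces two extensions of one condition. We will reflect the second into $M$ and amalgamate the reflection with the first. A tie belonging to both extensions is counted once in each, with its respective index.

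**Lemma 11.** For all $p$, $\varepsilon\le\kappa$ and $n_0<\omega$, there are $\varepsilon$-extensions $p^0,p^1$ of $p$, with $p^0$ conservative, such that:

(i) They have the same $l$, the same $h_\xi$ for $\xi\in M$, and the same entries at levels in $M$.

(ii) Their ties of level below $\varepsilon$ are standard and have indices at least $n_0$. Any two of these ties with the same index have the same branches.

(iii) Every tie of $p^0$ below level $\varepsilon$ either has an end of its edge outside $M$, or shares its index with a tie of $p^1$ below level $\varepsilon$.

(iv) Let $\tau\in p^1$ be a tie of level $\eta<\varepsilon$ and index $k$. Then $\gamma\mapsto b_\gamma(k)$ is injective on $Y(\tau)$. Moreover, there is $\rho\in M$ with $\rho\le\eta$ such that $k$ is safe for $(S,Y(\tau),\rho)$ whenever $S$ is the support of a promise of $p^0$ of level below $\eta^*$.

*Proof.* We use induction on $\varepsilon$. If $p$ has no promise or tie below level $\varepsilon$, take $p^0=p^1=p$. Otherwise let $\eta$ be the largest level of such an atom.

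*Case 1: $\eta\in M$.* Apply Lemma 10(b) at $\eta+1$. Give each tie $\tau$ of level $\eta$ an index $k\ge n_0$ so large that $\gamma\mapsto b_\gamma(k)$ is injective on $Y(\tau)$, and $k$ is safe for $(S,Y(\tau),\eta)$ for all supports $S$ of promises in $p$ of level at most $\eta$. Then apply the induction hypothesis at $\eta$, with a lower bound exceeding $n_0$ and these indices.

Ties of level $\eta$ satisfy (iv) with $\rho=\eta$, by conservativity. They have the same indices in both extensions, which gives (iii). Everything else follows from the induction hypothesis.

*Case 2: $\eta\notin M$.* Put $\delta=\sup(M\cap\eta)$. Then $M\cap[\delta,\eta]=\varnothing$, and $M\cap\delta$ is cofinal in the limit ordinal $\delta$. Call a tie a *gap tie* if its level lies in $[\delta,\eta]$. A gap tie has a branch outside $M$.

Apply Lemma 10(b) at $\eta+1$, saturate, and call the result $p$ again. By (3), we can arrange that each gap tie is standard, has its own index, which is at least $n_0$, and has an isolated edge with an end outside $M$.

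Let $f$ be a fold of $p$ at $\delta$, with representatives chosen in $M$ whenever possible. Choose $\rho\in M\cap\delta$ above the levels of all promises in $p{\restriction}\delta$. Their supports are $\rho$-small.

By Lemma 9(a), $p\cup f(p{\restriction}\delta)$ is a condition. Apply Lemma 10(b) to it at $\eta+1$, obtaining $q$. Arrange that each gap tie $\tau$ of $q$ has an index $k$ such that:

- $k$ exceeds $n_0$ and all indices in $p$;
- $\gamma\mapsto b_\gamma(k)$ is injective on $Y(\tau)$;
- $k$ is safe for $(S,Y(\tau),\rho)$ for every support $S$ of a promise in $p{\restriction}\delta$.

Choose $n_1>n_0$ above all indices in $p$ and $q$, so large that no $b_\gamma(k)$ with $k\ge n_1$ lies on an edge of $p$. Apply the induction hypothesis to $(q,\delta,n_1)$, obtaining $q^0$ and $q^1$.

Put $p^1=q^1$. Let $p^0$ be the pullback of $q^0$ along $f$ given by Lemma 9(b), with $d=\varnothing$. It is a conservative $\delta$-extension of $p$.

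For (i), only the assertion about $h$ needs checking. Let $\xi\in M$. By the choice of representatives, either $\hat\xi=\xi$, or $\xi$ and $\hat\xi$ are joined by edges of level above $\eta$. In both cases $h_\xi h_{\hat\xi}^{-1}$ is the same in $p$ and in $q^0$. Hence $h^{p^0}_\xi=h^{q^0}_\xi=h^{q^1}_\xi$.

The gap ties of $p^0$ keep their indices from $p$, and those of $p^1$ keep theirs from $q$. So they satisfy (ii) and (iii). Those of $p^1$ satisfy (iv) with our $\rho$, because $p^0$ is a conservative $\delta$-extension of $p$.

Finally consider the levels below $\delta$. The substitution $f$ fixes every $b_\gamma(k)$ with $k\ge n_1$ and maps no other coordinate to it. So each tie of $p^0{\restriction}\delta$ is standard, with the same branches and index as its image in $q^0$. Also, such a coordinate belongs to the support of a promise $a\in p^0{\restriction}\delta$ exactly when it belongs to the support of $f(a)\in q^0$. Thus (ii)–(iv) at these levels follow from the corresponding properties of $q^0$ and $q^1$. ∎

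**Lemma 12.** $\mathbb Q$ is ccc.

*Proof.* Fix $i\in\omega_1\setminus M$. Apply Lemma 11 to $p_i$ with $\varepsilon=\kappa$, and saturate $p^0$ and $p^1$.

Define cores as in Lemma 6, recording the values of active coordinates and the entries at each level in use. By (i), the cores of $p^0$ and $p^1$ are compatible. The restriction of the core of $p^0$ to $M$ is an element of $M$.

For each index $k$ used in $p^1$, let $\alpha_k,\beta_k,\eta_k,Y^k$ be the branches, the level and the tame set of the ties with that index. Let $\rho_k$ be as in (iv). Let $\theta_k$ be the least ordinal of $M$ above $\eta_k$.

By elementarity there are $i'\in M\cap\omega_1$ and a saturated condition $p'\supseteq p_{i'}$ in $M$ such that:

- $p'$ has the same $l$ as $p^0$, and its core is compatible with the restriction to $M$ of the core of $p^0$;
- its ties are standard and use exactly the indices used in $p^1$;
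- all its ties of index $k$ have the same branches $\alpha'_k,\beta'_k\in Y^k$, and their level $\eta'_k$ lies in $[\rho_k,\theta_k)$;
- if $\alpha_k,\beta_k\in M$, then $\alpha'_k=\alpha_k$ and $\beta'_k=\beta_k$.

Indeed, $i$ and $p^1$ witness this statement, and its parameters lie in $M$. Since $\eta'_k\in M$, we have $\eta'_k<\eta_k^*$.

We claim that $p^0\cup p'$ is a condition. The domain of the core of $p'$ is contained in $M$, so the two cores are compatible. This gives (C1) and (C2).

Keep the indices of the ties, choosing either index for a tie that belongs to both conditions. Before time $l$, choose $h$ to give the recorded values. From time $l$ on, assign to the finitely many ends of edges permutations under which the odd numbers have pairwise disjoint preimages. The two ends of an edge may be taken distinct: by (iv) this holds for $p'$, and by (iii) and (iv) it holds for $p^0$, where the edges of gap ties were chosen with distinct ends in Lemma 10(b). All ties are standard, so (S1) holds.

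It remains to check (S2). Edges with different indices are disjoint. So a nontrivial component consists of at most one edge $e$ from $p^0$ and at most one edge $e'$ from $p'$, with a common index $k$. If both are present, then $e$ has branches $\alpha_k,\beta_k$, by (ii).

First consider a promise of $p^0$, of level $\zeta$ and support $S$. A path violating (S2) must use $e'$. Hence $\zeta\le\eta'_k<\eta_k^*$. The map $\gamma\mapsto b_\gamma(k)$ is injective on $Y^k$, and the edges of the path have levels at least $\rho_k$. So the ends of the path are $b_\gamma(k)$ and $b_{\gamma'}(k)$ for distinct $\gamma\equiv_{\rho_k}\gamma'$ in $Y^k$. Both ends lie in $S$, which contradicts (iv).

Now consider a promise of $p'$. Its support is countable and belongs to $M$, so it is contained in $M$. A simple path violating (S2) must use $e$, with $e\ne e'$. An end of $e$ outside $M$ lies neither in the support nor on $e'$, so it cannot lie on this path. Thus both ends of $e$ are in $M$. By (iii) and (ii), $e$ has branches $\alpha_k,\beta_k$. These belong to $M$ by (iv) and (3). But then $e=e'$, a contradiction.

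So $p_i$ and $p_{i'}$ are compatible, and $i\ne i'$. ∎

### 4.5. The extension

Let $G$ be $\mathbb Q$-generic over $V$. Its values define $x_\xi\in\omega^\omega$ for $\xi\in\Lambda$. By Lemma 10(a), its entries $[\varepsilon,k,n]$ define functions $d_\varepsilon\in\omega^\omega$ by $d_\varepsilon(k)=n$. Put
$$O_\xi=\{m:x_\xi(m)\text{ is odd}\}.$$

**The sets $O_\xi$ generate a filter.** Let $Z\subseteq\Lambda$ be finite. By Lemma 10(b), any condition has an extension whose edges miss $Z$. We may take $l$ as large as we like, and change $h_{\xi,l}$ for $\xi\in Z$ so that $h_{\xi,l}(0)$ is odd. We then increase $l$ and add these values. So $\bigcap_{\xi\in Z}O_\xi$ is infinite.

**$\mathfrak b=\mathfrak d=\kappa$.** Let $\dot g$ name an element of $\omega^\omega$. Let $F_k$ consist of the pairs $(d,n)$, where $d$ ranges over a maximal antichain deciding $\dot g(k)$ and $d$ forces $\dot g(k)=n$. By Lemmas 12 and 8(d), for all large $\varepsilon$ this defines promises $[F,j]$ of level $\varepsilon$.

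By Lemma 10(b), any condition has an extension whose edges are pairwise disjoint and in which no edge of level at least $\varepsilon$ has both ends in the support of $F$. We can then add $[F,j]$ with $j$ large. Therefore
$$\text{for all large }\varepsilon<\kappa,\quad\Vdash\dot g\le^*d_\varepsilon.\tag{4}$$
Since $\kappa$ remains regular, $\mathfrak b=\mathfrak d=\kappa=\mu^+$.

**No P-filter contains all the $O_\xi$.** Suppose $\mathcal F$ is such a P-filter. For each $\alpha\in T$, choose $Z_\alpha\in\mathcal F$ and $g_\alpha\in\omega^\omega$ with
$$Z_\alpha\setminus O_{b_\alpha(k)}\subseteq g_\alpha(k)\quad\text{for all }k.$$
Fix names for the $g_\alpha$ in $V$. By (4) and Lemma 8(a), there are $\alpha\ne\beta$ such that $g=\max(g_\alpha,g_\beta)\le^*d_\varepsilon$, where $\varepsilon=\Delta(\alpha,\beta)$.

By Lemma 10(c) and (S1), for every large $m$ there is a $k$ with $d_\varepsilon(k)\le m$ and $m\notin O_{b_\alpha(k)}\cap O_{b_\beta(k)}$. If also $m\in Z_\alpha\cap Z_\beta$, then
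$$d_\varepsilon(k)\le m<g(k).$$
Only finitely many pairs $(k,m)$ satisfy this. So $Z_\alpha\cap Z_\beta$ is finite, a contradiction.

Since $|\Lambda|=\mu<\mathfrak b$, Theorem B follows. ∎
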